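\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tu}{\tilde u}

\begin{document}
\title[Lagrangian phase equation with Osgood continuous phase]{On the Dirichlet problem for the Lagrangian phase equation with Osgood continuous phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all moduli of continuity $\omega$ of a critical and supercritical phase for which the Dirichlet problem for the Lagrangian phase equation, in dimension $n\geq3$, always has a solution that is locally $C^{2,\alpha}$ for every $\alpha<1$. Apart from the obvious H\"older requirement, the condition is $\int_0^1dt/\omega(t)=\infty$. In particular, log-Lipschitz phases are allowed. The proof rests on a new interior $C^2$ estimate and on an interior gradient estimate that needs no modulus of continuity. For smooth data we also prove smoothness up to the boundary.
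\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Dirichlet problem for the Lagrangian phase equation
\begin{align}\label{eq}
F(D^2u):=\sum_{i=1}^n\arctan\lambda_i=\theta(x),
\end{align}
in which $\lambda_1,\dots,\lambda_n$ denote the eigenvalues of $D^2u$. The equation comes from the calibrated geometry of Harvey and Lawson \cite{HL}. It prescribes the Lagrangian angle of the graph $(x,Du(x))\subset\mathbb C^n$, whose mean curvature vector is $J\nabla_g\theta$. Constant phases correspond to special Lagrangian graphs.

Following Yuan \cite{Y06}, we call the phase critical and supercritical if
\begin{align*}
|\theta|\geq\Theta:=\frac{(n-2)\pi}{2}.
\end{align*}
Outside this range there are singular solutions even for constant phases \cite{NV,WdY13}. For $|\theta|>\Theta$, the Dirichlet problem was solved by Collins, Picard and Wu \cite{CPW}; see also \cite{B2,CNS}. Lu \cite{Lu} treated the whole range $|\theta|\geq\Theta$, with $C^{1,1}$ phase and $C^{1,1}$ boundary data. Bhattacharya, Mooney and Shankar \cite{BMS} allowed continuous boundary data for $C^2$ phases, and Ding \cite{D} allowed Lipschitz phases for $C^{1,1}$ boundary data. Most recently, Chen, Zhou and Zhu \cite{CZZ} proved that for a Lipschitz phase every continuous viscosity solution is locally $C^{2,\alpha}$ for all $\alpha<1$. This fails for H\"older phases \cite{B1}.

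We show that the threshold lies beyond Lipschitz continuity, and we locate it exactly.

\begin{defi}
A modulus is a continuous, concave, nondecreasing function $\omega:[0,\infty)\to[0,\infty)$ that vanishes exactly at $0$. A function $\theta$ has modulus $\omega$ if $|\theta(x)-\theta(y)|\leq\omega(|x-y|)$ for all $x,y$.
\end{defi}

\begin{theo}\label{main}
Let $n\geq3$, let $\Omega\subset\R^n$ be a bounded, strictly convex domain, and let $\omega$ be a modulus. The following are equivalent.
\begin{enumerate}
\item[(a)] The modulus satisfies the Osgood condition
\begin{align}\label{osgood}
\int_0^1\frac{dt}{\omega(t)}=\infty,
\end{align}
and
\begin{align}\label{holder}
\omega(t)=O(t^\alpha)\ \text{ as }t\to0,\quad\text{for every }\alpha<1.
\end{align}
\item[(b)] For every $\varphi\in C(\partial\Omega)$ and every $\theta$ on $\overline\Omega$ with modulus $\omega$ and $\Theta\leq|\theta|<\frac{n\pi}2$, the problem
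\begin{align}\label{DP}
\begin{cases}
F(D^2u)=\theta(x)&\text{in }\Omega,\\
u=\varphi&\text{on }\partial\Omega
\end{cases}
\end{align}
has a solution $u\in C(\overline\Omega)$ that belongs to $C^{2,\alpha}_{loc}(\Omega)$ for every $\alpha<1$.
\end{enumerate}
The solution in {\rm(b)} is the only continuous viscosity solution. It belongs to $C^{0,1}(\overline\Omega)$ if $\partial\Omega$ is $C^2$ and uniformly convex and $\varphi\in C^{1,1}(\partial\Omega)$. If \eqref{osgood} fails, then for some data as in {\rm(b)} there is no solution in $C^2(\Omega)\cap C(\overline\Omega)$.
\end{theo}

Strict convexity means here only that $\Omega$ is convex and $\partial\Omega$ contains no segment. By Schauder theory, the theorem contains the main theorem of \cite{Lu}.

\begin{rema}
Moduli that behave near $0$ like $t\ln\frac1t$ or $t\ln\frac1t\ln\ln\frac1t$ give classical solutions, while $t(\ln\frac1t)^{1+\epsilon}$ does not. Condition \eqref{holder} is plainly necessary for {\rm(b)}. It follows from \eqref{osgood} whenever $\ln\omega(t)/\ln t$ has a limit at $0$, so for these moduli $C^2$ solvability is equivalent to \eqref{osgood} alone. We do not decide $C^2$ solvability for all the oscillating moduli that satisfy \eqref{osgood} but not \eqref{holder}.
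\end{rema}

The main step is an interior $C^2$ estimate.

\begin{theo}\label{C2}
Let $n\geq3$ and let $u$ be a smooth solution of \eqref{eq} in $B_2\subset\R^n$ with $|\theta|\geq\Theta$.
\begin{enumerate}
\item If $\theta$ has a modulus $\omega$ satisfying \eqref{osgood} and \eqref{holder}, then
\begin{align*}
|D^2u(0)|\leq C(n,\omega,\osc_{B_2}u).
\end{align*}
\item If $|D\theta|\leq L$ and $\osc_{B_2}\theta\leq\pi-\delta$ for some $\delta>0$, then
\begin{align*}
|D^2u(0)|\leq e^{C(1+L)},\qquad C=C(n,\delta,\osc_{B_2}u).
\end{align*}
\end{enumerate}
\end{theo}

The dependence on $L$ in (2) is optimal. Indeed, let $u=h(x_1)+\frac a2(x_2^2+\dots+x_n^2)$, where $a=a(n)$ is large, $h(0)=h'(0)=0$ and $h''(t)=(e^{-2L}+L^2t^2)^{-1/2}$. Then $|D\theta|\leq L$, $\osc\theta<\frac\pi2$ and $u_{11}(0)=e^L$, while $|Du|$ stays bounded in $B_2$ as $L\to\infty$.

The second ingredient is a gradient estimate in which the regularity of the phase plays no role.

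\begin{theo}\label{C1}
Let $n\geq3$ and let $u\in C^2(B_R)$ solve \eqref{eq} with $|\theta|\geq\Theta$ and $\osc_{B_R}\theta\leq\pi-\delta$ for some $\delta>0$. Then
\begin{align*}
|Du(0)|\leq\frac{24}{R}\osc_{B_R}u+\frac{(n+1)R}{\delta}.
\end{align*}
\end{theo}

The hypothesis on $\osc\theta$ holds whenever $|\theta|\leq\frac{n\pi}2-\delta$. Our tools also extend the global regularity of \cite{CPW,B2} on uniformly convex domains to variable phases that reach the critical value.

\begin{theo}\label{global}
Let $n\geq3$ and let $\Omega\subset\R^n$ be bounded, smooth and uniformly convex. Let $\varphi\in C^\infty(\partial\Omega)$, and let $\theta\in C^{1,1}(\overline\Omega)$ satisfy $\Theta\leq|\theta|<\frac{n\pi}2$. Then the solution of \eqref{DP} lies in $C^{3,\alpha}(\overline\Omega)$ for every $\alpha<1$. It lies in $C^\infty(\overline\Omega)$ if $\theta$ does.
\end{theo}

For constant phases, interior $C^2$ estimates are due to Warren and Yuan \cite{WY09,WY10} and to Wang and Yuan \cite{WdY14}. They were extended to $C^{1,1}$ phases in \cite{B1,Lu}, to Lipschitz supercritical phases by Zhou \cite{Z1}, and to Lipschitz critical and supercritical phases, by a compactness argument, by Ding \cite{D}. In support of the sharpness of the Lipschitz condition, Ding describes families with $|D^2u_\epsilon(0)|\to\infty$ and $|D\theta_\epsilon|\leq\phi(|x|+\epsilon)$, for any $\phi$ that blows up at $0$. By Theorem \ref{C2}, for $n\geq3$ and $\phi(t)=\ln\frac4t$ such a family cannot have bounded oscillation. Interior gradient estimates in the range $|\theta|\geq\Theta$ were known for $C^2$ phases \cite{BMS} and for Lipschitz phases \cite{CZZ}. For Hessian quotient equations, right-hand sides with modulus $t\ln^p\frac1t$ are studied in the recent preprint \cite{HQ}.

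Our proof of Theorem \ref{C2} builds on the integral method of \cite{WY09,WY10,WdY14}. We use a Jacobi inequality for $\ln\Delta u$ with the second derivatives of $\theta$ in divergence form, following Qiu \cite{Q} and Zhou \cite{Z1,Z2}. Two obstacles remain. First, the mean curvature is unbounded, so the Michael--Simon inequality gives no uniform constant. We replace it by the isoperimetric inequality for almost calibrated Lagrangians, which appears in the work of Neves \cite{N}. Second, the Jacobi inequality still contains $|D\theta|^2$. We therefore mollify $u$ at a variable scale tied to its local $C^{2,\alpha}$ radius. Where this radius is at least a negative power of $\Delta u$, the error is of the size that the Osgood condition can handle. Where it is smaller, we show that the third derivatives concentrate, and the good term of the Jacobi inequality absorbs the error. This last step uses Savin's small perturbation theorem \cite{Sa,Fan}, which Shankar \cite{Sh} applied to the constant phase equation in a different way. Theorem \ref{C1} is proved by the doubling of variables of Ishii and Lions \cite{IL}.

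Section 2 contains preliminary material. Theorem \ref{C2} is proved in Section 3, assuming Theorem \ref{C1}, whose independent proof is in Section 4. Theorems \ref{main} and \ref{global} are proved in Section 5.

\section{Preliminaries}

Throughout, $n\geq3$. Replacing $u$ by $-u$, we consider only phases $\theta\geq\Theta$. We write $|A|$ for the operator norm of a symmetric matrix, and we put $\K=\{A:F(A)\geq\Theta\}$.

Let $u$ be any smooth function and $\theta=F(D^2u)$. The graph of $Du$ has metric $g=I+(D^2u)^2$ and volume form $dv_g=Vdx$, where
\begin{align}\label{det}
Ve^{\ii\theta}=\det(I+\ii D^2u)=\sum_{k=0}^n\ii^k\sigma_k(D^2u).
\end{align}
At a point where $D^2u$ is diagonal, put $g_i=1+\lambda_i^2$. The following formulas are standard; see \cite{B1,Lu}:
\begin{gather}
\theta_k=\sum_i\frac{u_{iik}}{g_i},\qquad
\theta_{kk}=\sum_i\frac{u_{iikk}}{g_i}-\sum_{i,j}\frac{\lambda_i+\lambda_j}{g_ig_j}u_{ijk}^2,\label{diff}\\
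\Delta_gf=\sum_i\frac{f_{ii}-\lambda_i\theta_if_i}{g_i},\qquad
(\ln V)_k=\sum_i\frac{\lambda_iu_{iik}}{g_i}.\label{lap}
\end{gather}
Moreover, $DF(A)=(I+A^2)^{-1}$ and $|D^2F(A)|\leq C(n)$ for all symmetric $A$.

\begin{lemm}\label{eigen}
Let $A\in\K$ have eigenvalues $\lambda_1\geq\dots\geq\lambda_n$ and trace $S$.
\begin{enumerate}
\item $\K$ is convex. For $1\leq k\leq n-1$, we have $\sigma_k(A)\geq0$ and $\partial\sigma_k/\partial A\geq0$.
\item $\lambda_{n-1}>0$, $\ 1/\sqrt3\leq\lambda_1=|A|\leq S$, $\ S\geq\sqrt3$, and $\lambda_i+\lambda_j\geq c(n)/S$ for $i\neq j$.
\item If $\lambda_n=-\mu<0$, then $\sum_{j<n}1/\lambda_j\leq1/\mu$. Hence $\lambda_1\geq(n-1)\mu$ and $\sum_{j<n}\lambda_j\geq(n-1)^2\mu$.
\end{enumerate}
\end{lemm}

\begin{proof}
Convexity is \cite[Lemma 2.1]{Y06}. By \cite[Lemma 2.1]{WdY14}, $A$ lies in the closure of the G\aa rding cone $\Gamma_{n-1}$, which gives the rest of (1). By convexity and symmetry, $\frac SnI\in\K$, so $S/n\geq\cot\frac\pi n\geq1/\sqrt3$. Also
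\begin{align*}
\arctan\lambda_{n-1}+\arctan\lambda_n\geq\sum_{j\leq n-2}\Big(\frac\pi2-\arctan\lambda_j\Big)\geq\arctan\frac1{\lambda_1}.
\end{align*}
Since $\arctan$ is odd, increasing and $1$-Lipschitz, $\lambda_{n-1}+\lambda_n\geq\arctan(1/\lambda_1)$, and (2) follows. In (3), the phase condition reads $\sum_{j<n}\arctan(1/\lambda_j)\leq\arctan(1/\mu)$, and $\arctan$ is subadditive on $[0,\infty)$.
\end{proof}

For the interior estimate we work under the hypothesis
\begin{align}\label{H}
u\in C^\infty(B_4),\qquad\theta\geq\Theta,\qquad\osc\theta\leq\pi-\delta,\qquad|Du|\leq M.
\end{align}
No derivative of $\theta$ enters the constants of the next lemma.

\begin{lemm}\label{sobolev}
{\rm(1)} Let $u$ be smooth on the closure of a bounded smooth open set $U$, with $\osc_U\theta\leq\pi-\delta$. Then, with $C=C(n,\delta)$,
\begin{align*}
\Vol_g(U)^{\frac{n-1}n}\leq C\,\mathrm{Area}_g(\partial U),\qquad
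\|f\|_{L^{\frac n{n-1}}(U,dv_g)}\leq C\int_U|\nabla_gf|\,dv_g
\end{align*}
for all Lipschitz $f$ vanishing on $\partial U$.

{\rm(2)} Assume \eqref{H} and let $\frac14\leq R\leq1$. For Lipschitz $f\geq0$ we have, with $C=C(n,\delta,M)$,
\begin{align*}
\int_{B_R}f\,dv_g\leq C\Big(\int_{B_{2R}}|\nabla_gf|\,dv_g+\int_{B_{2R}}f\,dx\Big).
\end{align*}
In particular, $\Vol_g(B_1)\leq C$.
\end{lemm}

\begin{proof}
(1) Let $\theta_0$ be the midpoint of the range of $\theta$. By \eqref{det}, the exact form $\mathrm{Re}(e^{-\ii\theta_0}dz_1\wedge\dots\wedge dz_n)$ restricts on the graph to $\cos(\theta-\theta_0)dv_g\geq\sin\frac\delta2\,dv_g$. By the isoperimetric theorem of Federer and Fleming \cite{FF}, the graph over $\partial U$ bounds an integral current of mass at most $C(n)\mathrm{Area}_g(\partial U)^{n/(n-1)}$. The form has the same integral over this current as over the graph. This proves the first inequality, and the second follows by the coarea formula.

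(2) Let $I$ denote the bracket on the right, and let $T_k=\partial\sigma_k/\partial A$, evaluated at $D^2u$. This tensor is divergence free, so for compactly supported Lipschitz $\phi$ and $1\leq k\leq n$,
\begin{align}\label{parts}
k\int\phi\,\sigma_k\,dx=-\int T_kD\phi\cdot Du\,dx.
\end{align}
The $j$th eigenvalue of $T_k$ is bounded by $CV/\sqrt{g_j}$, so $|T_kD\phi|\leq CV|\nabla_g\phi|$. For $k\leq n-1$ we also have $0\leq T_k\leq n\sigma_{k-1}$. Taking $\phi$ to be $f$ times a cutoff, we get for these $k$ and $R\leq s<s'\leq2R$
\begin{align*}
\int_{B_s}f\sigma_k\,dx\leq CI+\frac C{s'-s}\int_{B_{s'}}f\sigma_{k-1}\,dx.
\end{align*}
By induction, $\int_{B_{3R/2}}f\sigma_k\,dx\leq CI$ for $0\leq k\leq n-1$. As in \cite{WdY14},
\begin{align}\label{conf}
V\sum_j\frac1{g_j}=\mathrm{Re}\Big(e^{-\ii\theta}\sum_j\prod_{l\neq j}(1+\ii\lambda_l)\Big)\leq n\sum_{k=0}^{n-1}\sigma_k.
\end{align}
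Let $\eta\in C_c^\infty(B_{3R/2})$ be a cutoff equal to $1$ on $B_R$. Since $V\leq C\,\mathrm{Re}(e^{-\ii\theta_0}\sum\ii^k\sigma_k)$, formula \eqref{parts} with $\phi=\eta^2f$ gives
\begin{align*}
\int\eta^2f\,dv_g\leq CI+C\int\eta f|\nabla_g\eta|\,dv_g
\leq CI+\frac12\int\eta^2f\,dv_g+C\int f|\nabla_g\eta|^2dv_g.
\end{align*}
The last integral is at most $CI$ by \eqref{conf}.
\end{proof}

We use the following case of Fan's inhomogeneous version \cite[Theorem 1.7]{Fan} of Savin's theorem \cite{Sa}. \emph{Let $\mathcal F$ be a nondecreasing $C^2$ function on symmetric matrices with $\mathcal F(0)=0$, $D\mathcal F(0)=I$ and $|D^2\mathcal F|\leq C(n)$, and let $0<\alpha<1$. There are $\epsilon_0,C>0$, depending only on $n$ and $\alpha$, such that if $\mathcal F(D^2W)=f$ in $B_1$ and $\|W\|_{L^\infty}+\|f\|_{C^\alpha}\leq\epsilon_0$, then $\|W\|_{C^{2,\alpha}(B_{1/2})}\leq C$.} For the operator $F$, this yields constants that are polynomial in the Hessian.

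\begin{lemm}\label{flat}
Let $A$ be symmetric, $K=1+|A|$, $0<\kappa\leq K^{-4}$ and $0<\alpha<1$. Suppose that $w\in C^2(B_4)$ satisfies
\begin{align*}
F(A+D^2w)=F(A)+f,\qquad\|w\|_{L^\infty(B_4)}+\|f\|_{C^\alpha(B_4)}\leq\epsilon_0\kappa.
\end{align*}
Then $\|D^2w\|_{C^\alpha(B_2)}\leq C(n,\alpha)K^3\kappa$.
\end{lemm}

\begin{proof}
Let $G=(I+A^2)^{1/2}$, so that $I\leq G\leq KI$. For $y\in B_2$, the quoted theorem applies to
\begin{align*}
W(\xi)=\kappa^{-1}w(y+G^{-1}\xi),\qquad\mathcal F(N)=\kappa^{-1}\big(F(A+\kappa GNG)-F(A)\big).
\end{align*}
It gives $|D^2w|\leq CK^2\kappa$ and $[D^2w]_\alpha\leq CK^3\kappa$ in $B_{1/(2K)}(y)$. For pairs of points at distance at least $1/(2K)$, use the first of these bounds.
\end{proof}

\section{Interior $C^2$ estimate}

We begin with the Jacobi inequality. We shall apply it to a regularization of the solution, so we allow the Hessian to lie slightly outside $\K$.

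\begin{lemm}\label{jacobi}
There are $c_0,c_1\in(0,1)$ and $C$, depending only on $n$, with the following property. Let $u$ be smooth, and suppose that at each point $|D^2u-A|\leq c_1(\tr A)^{-8}$ for some $A\in\K$. Put
\begin{align*}
\theta=F(D^2u),\qquad S=\Delta u,\qquad b=\ln S,\qquad X=S^{-1}\sum_i\theta_i\partial_i.
\end{align*}
Then $S>1$, $|X|_g\leq C|D\theta|$, and
\begin{align}\label{J}
\dv_g(\nabla_gb-X)\geq2c_0\big(|\nabla_gb|^2+S^{-8}|D^3u|^2\big)-C|D\theta|^2.
\end{align}
\end{lemm}

\begin{proof}
We work at a point where $D^2u$ is diagonal, with $\lambda_1\geq\dots\geq\lambda_n$. In Steps 1 and 2 we assume $D^2u\in\K$.

\emph{Step 1.} For $t\in\R^n$ define
\begin{align*}
q_i(t)=g_i\sum_j\lambda_jt_j^2+\sum_{j\neq i}(\lambda_i+\lambda_j)g_jt_j^2.
\end{align*}
We claim that if $\sum_jt_j=0$, then $\sum_j\lambda_jt_j^2\geq0$ and
\begin{gather}
\Big(\sum_jg_jt_j\Big)^2\leq(2-c)\,S\,q_i(t),\label{A1}\\
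g_i\sum_j\lambda_j^2t_j^2+\sum_jt_j^2\leq CS\,q_i(t).\label{A2}
\end{gather}
Put $y_j=\lambda_jt_j$ and $Y=\sum_jg_jt_j=\sum_j\lambda_jy_j$. Once $\sum\lambda_jt_j^2\geq0$ is known, Lemma \ref{eigen}(2) gives $\sum_{j\neq i}t_j^2\leq CSq_i$. Since $\sum t_j=0$, this bounds the second sum in \eqref{A2}.

If $\lambda_n\geq0$, then $q_i\geq\sum\lambda_jy_j^2$, so $Y^2\leq Sq_i$. Also $g_i\sum y_j^2\leq\lambda_1q_i$, and the claim follows.

Now let $\lambda_n=-\mu<0$. Since $\sum y_j/\lambda_j=0$,
\begin{align*}
\sum_j\lambda_jt_j^2=\sum_{j<n}\frac{(y_j-y_n)^2}{\lambda_j}-y_n^2\sum_j\frac1{\lambda_j}.
\end{align*}
We have $\sum1/\lambda_j\leq0$ by Lemma \ref{eigen}(3). Thus $\sum\lambda_jt_j^2\geq0$ and
\begin{align}\label{q}
q_i\geq g_i\sum_{j<n}\frac{(y_j-y_n)^2}{\lambda_j}+\sum_{j\neq i}(\lambda_i+\lambda_j)y_j^2.
\end{align}
In particular, $g_i(y_j-y_n)^2\leq Sq_i$ for all $j$. There is $l\in\{1,2\}\setminus\{i\}$ with $\lambda_i+\lambda_l\geq\lambda_1/2$, and for it $g_iy_l^2\leq CSq_i$. This proves \eqref{A2}. For \eqref{A1} we apply the Cauchy--Schwarz inequality in three cases. When $i<n$ we use the decomposition
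\begin{align*}
Y=\lambda_i(y_i-y_n)+(\lambda_i-\mu)y_n+\sum_{j\neq i,n}\lambda_jy_j.
\end{align*}

\emph{Case $i=1$.} Since $g_1/\lambda_2\geq\lambda_1$ and $(y_2-y_n)^2+y_2^2\geq y_n^2/2$, inequality \eqref{q} implies
\begin{align*}
q_1\geq\lambda_1(y_1-y_n)^2+\frac32(\lambda_1-\mu)y_n^2+\sum_{1<j<n}\lambda_jy_j^2.
\end{align*}
As $2\mu\leq\lambda_1\leq S$, we get $Y^2\leq\big(S+\mu+\frac23(\lambda_1-\mu)\big)q_1\leq\frac{11}6Sq_1$.

\emph{Case $1<i<n$.} Keep only the term $j=i$ of the first sum in \eqref{q}. For $j\neq i,n$ we have $\lambda_j^2/(\lambda_i+\lambda_j)=\lambda_j-(\lambda_i^{-1}+\lambda_j^{-1})^{-1}\leq\lambda_j-\mu$. Hence
\begin{align*}
Y^2\leq\Big(2\lambda_i-\mu+\sum_{j\neq i,n}\frac{\lambda_j^2}{\lambda_i+\lambda_j}\Big)q_i
\leq(2S-\lambda_1)q_i\leq\Big(2-\frac1n\Big)Sq_i.
\end{align*}

\emph{Case $i=n$.} Here $Y=\sum_{j<n}(\lambda_j-\mu)(1+\mu/\lambda_j)y_j$. Put $T=\sum_{j<n}\lambda_j$ and $a=(n-1)\mu$. The second sum in \eqref{q} gives
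\begin{align*}
Y^2\leq q_n\sum_{j<n}\Big(\lambda_j+\mu-\frac{\mu^2}{\lambda_j}\Big)\leq\Big(T+a-\frac{a^2}T\Big)q_n.
\end{align*}
Since $n\geq3$, we have $2S\geq2T-a$ and $T\geq2a$. So the last bracket is at most $2S-(T-a)^2/T\leq\frac74S$. The claim is proved.

\emph{Step 2.} Let $Q=\sum_{i,j,k}\frac{\lambda_i+\lambda_j}{g_ig_j}u_{ijk}^2$. We show that
\begin{align}\label{alg}
\frac QS-|\nabla_gb|^2\geq c\Big(|\nabla_gb|^2+\frac{|D\ln V|^2}{S^2}+\frac{|D^3u|^2}{S^8}\Big)-C|D\theta|^2.
\end{align}
Put $h_{ijk}=u_{ijk}/\sqrt{g_ig_jg_k}$ and $h^i=(h_{11i},\dots,h_{nni})$. Then $Q=Q_0+2\sum_iq_i(h^i)$, where $Q_0$ is the sum of $(\lambda_i+\lambda_j)g_kh_{ijk}^2$ over distinct $i,j,k$. By \eqref{diff}, the entries of $h^i$ add up to $H_i=\theta_i/\sqrt{g_i}$. Write $h^i=t^i+H_ie_n$, so that Step 1 applies to $t^i$, and abbreviate $q_i=q_i(t^i)$. By \eqref{A2} and $g_n\leq g_i$,
\begin{align*}
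g_i|\lambda_nt^i_nH_i|\leq C\sqrt{Sq_i}\,|\theta_i|,\qquad
(\lambda_i+\lambda_n)g_n|t_n^iH_i|\leq C\sqrt{Sq_i}\,|\theta_i|\quad(i\neq n).
\end{align*}
Also $g_i|\lambda_n|H_i^2\leq S\theta_i^2$. Hence $q_i(h^i)\geq(1-\epsilon)q_i-C_\epsilon S\theta_i^2$ for every $\epsilon>0$. Next,
\begin{align*}
\frac{Sb_i}{\sqrt{g_i}}=\sum_jg_jt^i_j+g_nH_i,\qquad
(\ln V)_i=\sqrt{g_i}\sum_j\lambda_jt^i_j+\lambda_n\theta_i,
\end{align*}
and in each formula the last term is at most $CS|\theta_i|$ in absolute value. Let $E=(Q_0+\sum q_i)/S$. For small $\epsilon=\epsilon(n)$, \eqref{A1} gives
\begin{align*}
Q/S-|\nabla_gb|^2\geq cE-C|D\theta|^2.
\end{align*}
By \eqref{A1}, \eqref{A2} and Lemma \ref{eigen}(2),
\begin{align*}
|\nabla_gb|^2+S^{-2}|D\ln V|^2+S^{-2}\sum h_{ijk}^2\leq C(E+|D\theta|^2).
\end{align*}
Since $|D^3u|^2\leq CS^6\sum h_{ijk}^2$, we obtain \eqref{alg}.

\emph{Step 3.} By \eqref{diff} and \eqref{lap}, each term of \eqref{alg} is a quadratic form in the tensor $D^3u$. Its coefficients are functions of $\lambda$ with Lipschitz constant $C(n)$ on $\{\sum\lambda_i\geq1\}$. Under the hypothesis of the lemma, the eigenvalues of $D^2u$ differ from those of $A$ by at most $c_1(\tr A)^{-8}$. The resulting error in \eqref{alg} is at most $Cc_1S^{-8}|D^3u|^2$. So for small $c_1$ we have $S>1$ and $g_i\leq CS^2$, and \eqref{alg} holds with $c/2$ in place of $c$. The bound on $X$ follows. Finally, \eqref{diff} and \eqref{lap} give
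\begin{align*}
\dv_g(\nabla_gb-X)=\frac QS-|\nabla_gb|^2-\sum_i\frac{\lambda_i\theta_ib_i}{g_i}-\frac{D\theta\cdot(D\ln V-Db)}S.
\end{align*}
The last two terms are bounded by $C|D\theta|(|\nabla_gb|+S^{-1}|D\ln V|)$, and \eqref{J} follows.
\end{proof}

In the next three lemmas, $u$ satisfies \eqref{H} and $\theta$ has a modulus $\omega$ satisfying \eqref{osgood} and \eqref{holder}. Constants may depend on $n,\delta,M,\omega$. Multiplying $\omega$ by a constant, we assume $\omega(1)\geq1$. Put
\begin{align*}
\Lambda(t)=\frac{\omega(t)}t,\qquad\beta=\frac1{10n},\qquad\gamma=\frac{\beta}{10(n+1)}.
\end{align*}
The function $\Lambda$ is nonincreasing, $\Lambda\geq1$ on $(0,1]$, and $\Lambda(st)\leq\Lambda(t)/s$ for $s\leq1$.

Let $r_0<1/100$ be small. For $x\in B_3$, let $\rho(x)$ be the largest $r\leq r_0$ such that
\begin{align}\label{rho}
\sup_{B_r(x)}|D^2u|\leq r^{-\gamma},\qquad[D^2u]_{C^{3/4}(B_r(x))}\leq r^{-3/4}.
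\end{align}
These conditions pass to every ball contained in $B_r(x)$. Hence the positive function $\rho$ is $1$-Lipschitz. In the next two proofs the constants $C$ do not depend on $r_0$.

\begin{lemm}\label{reg}
There is $\tu\in C^\infty(B_2)$ whose phase $\tilde\theta=F(D^2\tu)$ satisfies, in $B_2$,
\begin{align*}
|D^2\tu-D^2u|\leq C\rho^3,\qquad|D\tilde\theta|\leq C\Lambda(\rho^5).
\end{align*}
\end{lemm}

\begin{proof}
Choose a maximal family of points $x_j\in\overline B_2$ for which the balls $B_{\rho_j/20}(x_j)$ are disjoint, where $\rho_j=\rho(x_j)$. Since $\rho$ is $1$-Lipschitz, the balls $B_{\rho_j/4}(x_j)$ cover $\overline B_2$, the balls $B_{\rho_j/2}(x_j)$ have bounded overlap, and $\rho$ is comparable to $\rho_j$ on $B_{\rho_j/2}(x_j)$. Take a partition of unity $\zeta_j\in C_c^\infty(B_{\rho_j/2}(x_j))$ on $B_2$ with $|D^k\zeta_j|\leq C\rho_j^{-k}$ for $k\leq3$. Let $\phi_j$ be a standard radial mollifier of radius $\rho_j^5$, and set
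\begin{align*}
u^j=u*\phi_j,\qquad\tu=\sum_j\zeta_ju^j=u+\sum_j\zeta_j(u^j-u).
\end{align*}
Let $x\in\supp\zeta_j$ and $\rho=\rho(x)$. By \eqref{rho}, the oscillation of $D^2u$ on $B_{\rho_j^5}(x)$ is at most $C\rho^3$. Therefore, at $x$,
\begin{align*}
|D^k(u^j-u)|\leq C\rho^{5-k}\quad(k=0,1,2),\qquad|D^3u^j|\leq C\rho^{-2}.
\end{align*}
This gives the first assertion, and also $D^3\tu=\sum\zeta_jD^3u^j+O(\rho^2)$. Since $DF$ and $D^2F$ are bounded,
\begin{align*}
\tilde\theta_k(x)=\sum_j\zeta_j(x)\,DF(D^2u(x))\cdot D^2u^j_k(x)+O(\rho).
\end{align*}
By Taylor's formula for $F$, the factor multiplying $\zeta_j(x)$ is
\begin{align*}
&\int\partial_k\phi_j(x-y)\,DF(D^2u(x))\cdot\big(D^2u(y)-D^2u(x)\big)\,dy\\
&\qquad=\int\partial_k\phi_j(x-y)\big(\theta(y)-\theta(x)+O(\rho^6)\big)\,dy.
\end{align*}
Its absolute value is at most $C\Lambda(\rho_j^5)+C\rho\leq C\Lambda(\rho^5)$.
\end{proof}

We call $x\in B_1$ a \emph{concentration point} if
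\begin{align*}
2\rho(x)\leq r_0\qquad\text{and}\qquad2|D^2u(x)|\leq(2\rho(x))^{-\gamma}.
\end{align*}
At such a point the radius $\rho$ is smaller than the size of $D^2u(x)$ alone would force it to be.

\begin{lemm}\label{gap}
If $r_0$ is small enough, then at every concentration point $x$, with $r=\rho(x)$,
\begin{align*}
\int_{E_x}|D^3\tu|^2dy\geq r^{n-1},\qquad
E_x=\{y\in B_{10r}(x):|D^2\tu(y)-D^2\tu(x)|<r^\beta\}.
\end{align*}
\end{lemm}

\begin{proof}
Suppose that the inequality fails. Let $A=D^2u(x)$, so that $|A|\leq r^{-\gamma}$. For $y\in B_{10}$ put
\begin{align*}
w(y)&=r^{-2}\big(u(x+ry)-u(x)-rDu(x)\cdot y\big)-\tfrac12Ay\cdot y,\\
f(y)&=\min\big\{1,\ r^{-\beta}|D^2\tu(x+ry)-D^2\tu(x)|\big\}.
\end{align*}
Then $\|Df\|_{L^2(B_{10})}\leq Cr^{1/2-\beta}$. On $B_{10r}(x)$ we have $\rho\leq11r$, so $|D^2\tu-D^2u|\leq Cr^3$ there. With $s=r^{4\beta}$, \eqref{rho} gives $f\leq Cr^{2\beta}$ on $B_s$. By the Poincar\'e inequality,
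\begin{align}\label{fsmall}
\|f\|_{W^{1,1}(B_{10})}\leq C\sup_{B_s}f+Cs^{-n}\|Df\|_{L^1(B_{10})}\leq Cr^\beta.
\end{align}
Where $f<1$ we have $|D^2w|\leq Cr^\beta$. Since $|D^2u|\leq\Delta u$, we have everywhere $|D^2w|\leq\Delta w+(n+1)|A|$. Thus
\begin{align}\label{point}
|D^2w|\leq Cr^\beta+f\big(\Delta w+(n+1)|A|\big).
\end{align}

Let $N(R)=r^{-\gamma}+\sup_{B_R}|Dw|$, so that $N(10)\leq C/r$. Let $J=10n(n+1)=1/(10\gamma)$, $d=5/(2J)$ and $5\leq R\leq10$. Multiply \eqref{point} by a cutoff and integrate the term $f\Delta w$ by parts. By \eqref{fsmall},
\begin{align*}
\int_{B_{R-d}}|D^2w|\leq Cr^\beta N(R).
\end{align*}
Choose an affine $l$ such that $w-l$ and its gradient have mean zero on $B_{R-d}$. On this ball, $\|w-l\|_{L^1}\leq Cr^\beta N(R)$ and $|D(w-l)|\leq2N(R)$. By interpolation,
\begin{align}\label{interp}
\sup_{B_{R-d}}|w-l|\leq Cr^{\beta/(n+1)}N(R)=Cr^{1/J}N(R).
\end{align}
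The function $w-l+\frac12Ay\cdot y$ has phase $\theta(x+ry)$, so Theorem \ref{C1} applies to it. As $Dw(0)=0$, we obtain
\begin{align*}
N(R-2d)\leq Cr^{1/J}N(R)+Cr^{-\gamma}.
\end{align*}
Iterating $J$ times from $R=10$ gives $N(5)\leq Cr^{-\gamma}$. Now \eqref{interp} with $R=5$ gives $|w-l|\leq Cr^{9\gamma}$ in $B_4$.

By \eqref{holder}, $\|\theta(x+r\,\cdot)-\theta(x)\|_{C^{3/4}(B_4)}\leq Cr^{3/4}$. For small $r_0$, Lemma \ref{flat} therefore applies to $w-l$ with $\kappa=r^{5\gamma}$, and it yields
\begin{align*}
\|D^2w\|_{C^{3/4}(B_2)}\leq Cr^{2\gamma}\leq\tfrac12.
\end{align*}
Since $x$ is a concentration point, \eqref{rho} then holds with $2r$ in place of $r$. This contradicts the definition of $\rho(x)$.
\end{proof}

We have $\Delta u\leq n\rho^{-\gamma}$ and $8\gamma<1$. Hence we can fix $r_0$ so small that Lemma \ref{gap} holds, $|D^2\tu-D^2u|\leq1/(2n)$, and Lemma \ref{jacobi} applies to $\tu$. \emph{For the rest of this section, $g,V,S,b$ refer to $\tu$.} The metrics of $u$ and $\tu$ agree within a factor of $3$, so the inequalities of Lemma \ref{sobolev} remain valid in $B_2$.

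For $k\geq0$ define
\begin{align*}
m_0(k)=\Lambda(e^{-5k/\gamma}),\qquad m(k)=\sup_{s\geq0}e^{-c_0s/2}m_0(k+s).
\end{align*}
By \eqref{holder}, $m_0$ grows more slowly than every exponential. So $m$ is finite and locally Lipschitz, and
\begin{align}\label{m}
1\leq m_0\leq m,\qquad0\leq m'\leq\frac{c_0}2m.
\end{align}
Considering $s\leq k$ and $s>k$ separately gives $m(k)\leq Cm_0(2k)$. With $t=e^{-10k/\gamma}$, we find
\begin{align}\label{diverge}
\int_0^\infty\frac{dk}{m(k)}\geq c\int_0^1\frac{dt}{\omega(t)}=\infty.
\end{align}

The following integral Jacobi inequality no longer involves any derivative of the phase.

\begin{lemm}\label{integral}
Let $p\geq1$, and let $\chi>0$ be locally Lipschitz on $[0,\infty)$ with $-c_0\chi\leq\chi'\leq p\chi$. Then for $\eta\in C_c^\infty(B_1)$ with $0\leq\eta\leq1$,
\begin{align*}
\int\eta^2\chi(b)|\nabla_gb|^2dv_g\leq Cp^{2+1/\beta}\int_{\supp\eta}\chi(b)\big(m(b)^2+\|D\eta\|_\infty^2\big)dv_g.
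\end{align*}
\end{lemm}

\begin{proof}
Multiply \eqref{J} by $\eta^2\chi(b)$ and integrate by parts. Using $\chi'+2c_0\chi\geq c_0\chi$, $|\chi'|\leq p\chi$, Young's inequality and Lemma \ref{reg}, we get
\begin{align}\label{cacc}
\int\eta^2\chi|\nabla_gb|^2dv_g+\int P\,dx\leq Cp^2\int\eta^2\chi\,\Lambda(\rho^5)^2dv_g+C\int\chi|D\eta|^2dv_g,
\end{align}
where $P=\eta^2\chi(b)S^{-8}|D^3\tu|^2V$. By \eqref{holder}, $\Lambda(\rho^5)^2\leq C\rho^{-\gamma}$. Let $r_1=c_2p^{-1/\beta}$, with $c_2\leq1$ to be chosen. Three kinds of points contribute to the first integral on the right no more than the lemma allows:
\begin{itemize}
\item If $x$ is not a concentration point, then $\rho\geq ce^{-b/\gamma}$, so $\Lambda(\rho^5)\leq Cm(b)$.
\item If $\rho>r_1$, then $\Lambda(\rho^5)^2\leq C/r_1=Cc_2^{-1}p^{1/\beta}$.
\item If $\eta\leq20\rho\|D\eta\|_\infty$, then $\eta^2\Lambda(\rho^5)^2\leq C\|D\eta\|_\infty^2$.
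\end{itemize}
Let $Z$ be the set of remaining points. Let $x\in Z$, $r=\rho(x)\leq r_1$ and $y\in E_x$. Then $\eta(x)\leq2\eta(y)$. Also $|b(x)-b(y)|\leq nr^\beta\leq n/p$, so $\chi(b(x))\leq e^n\chi(b(y))$. Moreover, $V(x)\leq Cr^{-n\gamma}$, $S(y)\leq Cr^{-\gamma}$ and $V(y)\geq1$. Since $(n+9)\gamma\leq\frac12$, Lemma \ref{gap} gives
\begin{align*}
\big(\eta^2\chi\,\Lambda(\rho^5)^2V\big)(x)\leq Cr^{1-n-(n+9)\gamma}\int_{E_x}P\,dy
\leq C\int_{B_{10r_1}(x)}\frac{P(y)}{|x-y|^{n-1/2}}\,dy.
\end{align*}
Integrating in $x$, we see that $Z$ contributes at most $Cp^2r_1^{1/2}\int P\,dx\leq Cc_2^{1/2}\int P\,dx$ to the right side of \eqref{cacc}. For small $c_2$, the left side absorbs this term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C2}]
(1) Choose $s\leq1$ with $\omega(4s)\leq\pi/2$. Theorem \ref{C1} bounds $|Du|$ in $B_s$. After rescaling $B_s$ to $B_4$, we may assume \eqref{H} with $\delta=\pi/2$, and the phase still has modulus $\omega$. Define
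\begin{align*}
z=1+\int_0^b\frac{dk}{m(k)}.
\end{align*}
For $q\geq1$, regard $\chi=z^{q-1}/m^2$ as a function of $b$. By \eqref{m}, $-c_0\chi\leq\chi'\leq q\chi$. Lemma \ref{integral} gives
\begin{align}\label{z}
\int\eta^2z^{q-1}|\nabla_gz|^2dv_g\leq Cq^{2+1/\beta}\big(1+\|D\eta\|_\infty^2\big)\int_{\supp\eta}z^{q-1}dv_g.
\end{align}
Apply Lemma \ref{sobolev}(1) to $\eta z^q$, and use the Cauchy--Schwarz inequality, \eqref{z} and $z\geq1$. For $0<R<R'\leq\frac14$ we obtain
\begin{align*}
\Big(\int_{B_R}z^{\frac{qn}{n-1}}dv_g\Big)^{\frac{n-1}n}\leq\frac{Cq^{2+1/\beta}}{R'-R}\int_{B_{R'}}z^q\,dv_g.
\end{align*}
Iterating with $q_j=(\frac n{n-1})^j$ and radii $\frac18(1+2^{-j})$ gives $z(0)\leq C\int_{B_{1/4}}z\,dv_g$. Now use Lemma \ref{sobolev}(2), then \eqref{z} with $q=1$, and the inequality $z\leq1+b\leq S\leq2\Delta u$:
\begin{align*}
z(0)\leq C\int_{B_{1/2}}|\nabla_gz|\,dv_g+C\int_{B_{1/2}}z\,dx\leq C\Vol_g(B_1)+C\int_{B_{1/2}}\Delta u\,dx\leq C.
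\end{align*}
By \eqref{diverge}, this bounds $b(0)$, and hence $|D^2u(0)|\leq2e^{b(0)}$.

(2) By Theorem \ref{C1} and a fixed rescaling, we may again assume \eqref{H}. No regularization is needed: take $\tu=u$ and $m\equiv1+L$. The conclusion of Lemma \ref{integral} then follows directly from \eqref{J}, with $C=C(n)$. The argument above gives $b(0)/(1+L)\leq C(n,\delta,M)$.
\end{proof}

\section{Gradient estimate}

We compare the Hessians at two points. If the gradient is too large, the phase must be close to $\Theta$ at one of them and close to $\frac{n\pi}2$ at the other.

\begin{proof}[Proof of Theorem \ref{C1}]
By scaling we may take $R=1$. Put $M=\osc_{B_1}u$, $K=(n+1)/\delta$, $L=24M+K$ and $\phi(t)=t-t^2/2$. On $\overline B_{1/2}\times\overline B_{1/2}$ consider
\begin{align*}
\Phi(x,y)=u(x)-u(y)-L\phi(|x-y|)-4M(|x|^2+|y|^2).
\end{align*}
If $\Phi\leq0$, then taking $y=0$ and $x\to0$ gives $|Du(0)|\leq L$, as required.

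Suppose instead that $\Phi$ has a positive maximum at $(x,y)$. Then $x\neq y$, and both points are interior. Let $e=(x-y)/|x-y|$. If $\xi-\zeta=se$ with $s\in\R$, the second derivative of $\Phi$ in the direction $(\xi,\zeta)$ gives
\begin{align}\label{second}
u_{\xi\xi}(x)-u_{\zeta\zeta}(y)+Ls^2\leq8M(|\xi|^2+|\zeta|^2).
\end{align}
With $(\xi,\zeta)=(e,0)$ we get $u_{ee}(x)\leq8M-L\leq-K$. By Lemma \ref{eigen}(2), $D^2u(x)$ has nonnegative trace on every $2$-plane. Hence
\begin{align*}
u_{\xi\xi}(x)\geq(L-8M)|\xi|^2\qquad\text{for all }\xi\perp e.
\end{align*}
Every unit vector can be written as $\zeta=\xi-se$ with $\xi\perp e$. So \eqref{second} yields
\begin{align*}
u_{\zeta\zeta}(y)\geq(L-8M)|\xi|^2+Ls^2-16M\geq K.
\end{align*}
Thus all eigenvalues of $D^2u(y)$ are at least $K$, while one eigenvalue of $D^2u(x)$ is at most $-K$. It follows that
\begin{align*}
\theta(y)-\theta(x)>\Big(\frac{n\pi}2-\frac nK\Big)-\Big(\frac{(n-2)\pi}2+\frac1K\Big)=\pi-\delta,
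\end{align*}
which contradicts the hypothesis.
\end{proof}

\section{Proof of Theorem \ref{main} and Theorem \ref{global}}

We use two known facts.

The first is the existence theorem of \cite{CPW}. If the domain, the boundary values and the phase are smooth, $\Theta<\theta<\frac{n\pi}2$ on $\overline\Omega$, and there is a smooth subsolution with the given boundary values, then \eqref{DP} has a solution in $C^\infty(\overline\Omega)$. On a uniformly convex domain, $\varphi+K\psi$ is such a subsolution for large $K$. Here $\varphi$ is extended smoothly, and $\psi$ is a defining function with $D^2\psi\geq I$.

The second is that $-e^{-aF}$ is concave on the convex set $\K\cap\{|A|\leq R\}$ for large $a=a(n,R)$ \cite[Lemma 6.1]{BSWY}. As noted in \cite{CZZ}, the infimum of its tangent planes over this set is a concave, uniformly elliptic extension. So the Evans--Krylov theory \cite{CC,K} applies once the Hessian is bounded.

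\begin{proof}[Proof of Theorem \ref{main}]
\emph{Uniqueness.} Let $u\in C^2(\Omega)\cap C(\overline\Omega)$ solve \eqref{DP}, and let $v\in C(\overline\Omega)$ be a viscosity solution. For $\epsilon>0$ we have $F(D^2u-2\epsilon I)<\theta<F(D^2u+2\epsilon I)$. Hence $u+\epsilon|x|^2-v$ has no interior maximum, and $u-\epsilon|x|^2-v$ has no interior minimum. Letting $\epsilon\to0$ gives $u=v$.

\emph{{\rm(a)} implies {\rm(b)}.} Exhaust $\Omega$ by smooth, uniformly convex domains $\Omega_k\Subset\Omega$. Extend $\varphi$ continuously to $\overline\Omega$, and approximate it uniformly by smooth functions $\varphi_k$. Mollifying $\theta$ and adding small positive constants, we get smooth phases $\theta_k\to\theta$ on $\overline\Omega_k$. They have modulus $\omega$ and satisfy $\Theta<\theta_k<n\arctan K$ for a fixed $K$. Let $u_k\in C^\infty(\overline\Omega_k)$ solve the problem with data $\theta_k,\varphi_k$.

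For $x_0\in\partial\Omega$, choose an affine $l$ with $l(x_0)=0$, $|Dl|=1$ and $l>0$ on $\overline\Omega\setminus\{x_0\}$. Given $\epsilon>0$, there is $C_\epsilon$ such that for all large $k$
\begin{align}\label{barrier}
-\epsilon-C_\epsilon l+\frac K2|x-x_0|^2\leq\varphi_k-\varphi(x_0)\leq\epsilon+C_\epsilon l\qquad\text{on }\overline\Omega.
\end{align}
By comparison, the same bounds hold for $u_k-\varphi(x_0)$ in $\Omega_k$. In particular, the $u_k$ are uniformly bounded. Theorem \ref{C2}(1) bounds their Hessians on compact subsets of $\Omega$. Then \cite[Theorems 6.6 and 8.1]{CC} give local $C^{2,\alpha_0}$ bounds for some $\alpha_0>0$. A subsequence converges to a solution $u\in C^2(\Omega)$, which attains its boundary values continuously by \eqref{barrier}.

Fix $\alpha<1$ and $x\in\Omega$, and let $T$ be the second order Taylor polynomial of $u$ at $x$. By \eqref{holder}, Lemma \ref{flat} applies to $w(y)=r^{-2}(u-T)(x+ry)$ when $r$ is small. Thus $u\in C^{2,\alpha}_{loc}(\Omega)$.

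Now suppose that $\partial\Omega$ is $C^2$ and uniformly convex and that $\varphi\in C^{1,1}$. Then $l\geq c|x-x_0|^2$ on $\overline\Omega$. We may use the barriers in \eqref{barrier} for $u$ with $\epsilon=0$ and a uniform constant, after adding to them the linear part of $\varphi$ at $x_0$. This gives $|u(x)-\varphi(x_0)|\leq C|x-x_0|$. Theorem \ref{C1}, applied in the largest ball in $\Omega$ centered at $x$, then gives $|Du(x)|\leq C$.

\emph{{\rm(b)} implies {\rm(a)}.} We may assume $0\in\Omega$. The phase of a $C^{2,\alpha}$ function is $C^\alpha$. Applying (b) to $\theta=\Theta+\min\{\omega(|x|),1\}$ therefore gives \eqref{holder}.

Suppose that \eqref{osgood} fails. Choose $a$ with $(n-1)\arctan a>\Theta$, and put
\begin{align*}
v(x)&=|x_1|+\int_0^{|x_1|}\!\!\int_0^s\frac{dt}{\omega(t)}\,ds+\frac a2\sum_{i\geq2}x_i^2,\\
\theta(x)&=(n-1)\arctan a+\frac\pi2-\arctan\omega(|x_1|).
\end{align*}
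Then $\Theta<\theta<\frac{n\pi}2$, and $\theta$ has modulus $\omega$ because $\omega$ is subadditive. The function $v$ solves \eqref{eq} classically where $x_1\neq0$. At a point with $x_1=0$, no $C^2$ function touches $v$ from above. If one touches from below, its Hessian is at most $aI$ on $e_1^\perp$. So $n-1$ of its eigenvalues are at most $a$, and its phase is less than $\theta$. Hence $v$ is a viscosity solution that is not $C^1$. By the uniqueness argument, \eqref{DP} with $\varphi=v|_{\partial\Omega}$ has no solution in $C^2(\Omega)\cap C(\overline\Omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Approximate $\theta$ by smooth phases that are bounded in $C^2(\overline\Omega)$ and take values in $(\Theta,\frac{n\pi}2-\delta]$. It suffices to bound the Hessians of the corresponding solutions $u\in C^\infty(\overline\Omega)$ uniformly, since the global Evans--Krylov and Schauder estimates then apply. As in the previous proof, $|Du|\leq C$. Let $\nu$ be the outer unit normal, extended smoothly near $\partial\Omega$.

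\emph{Step 1.} Let $x_0\in\partial\Omega$, and let $w=a\cdot Du+h$ in $\overline\Omega\cap B_s(x_0)$, where $s$ is fixed. Here the vector field $a$ and the function $h$ are bounded in $C^2$, and $|a|\geq\frac12$. We claim that if $w\leq0$ on $\partial\Omega$ and $w(x_0)=0$, then $w_\nu(x_0)\geq-C$.

Put $\mathcal L=g^{ij}\partial_{ij}$. By \eqref{diff}, $\mathcal Lw\geq-C$. In coordinates that diagonalize $D^2u$,
\begin{align*}
|\nabla_gw|^2=\sum_i\frac{(a_i\lambda_i+O(1))^2}{g_i}\geq\frac18-C\tr g^{-1}.
\end{align*}
So $\mathcal Le^{Kw}\geq-C\tr g^{-1}$ for a large fixed $K$. For $K_2\gg K_1\gg1$, the function
\begin{align*}
e^{Kw}-1-K_1|x-x_0|^2+K_2\psi
\end{align*}
is a subsolution of $\mathcal L$ and is nonpositive on $\partial(\Omega\cap B_s(x_0))$. It therefore attains its maximum at $x_0$, and the claim follows.

\emph{Step 2.} We bound $D^2u$ on $\partial\Omega$. Let a prime denote restriction to the tangent space, and let $\mathrm{II}>0$ be the second fundamental form. Then
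\begin{align*}
(D^2u)'=(D^2\varphi)'+(u-\varphi)_\nu\,\mathrm{II},
\end{align*}
which is bounded. Step 1 with $w=\pm a\cdot D(u-\varphi)$, for a unit tangent field $a$, bounds the mixed derivatives. Since $\Delta u>0$, it remains to bound $u_{\nu\nu}$ from above. We use the minimum point argument of Trudinger \cite{T}.

Let $F'$ be the phase operator in dimension $n-1$. As $A_{\nu\nu}\to\infty$ with the other entries fixed, $F(A)$ increases strictly to $F'(A')+\frac\pi2$. The convergence is uniform when those entries are bounded \cite[Lemma 1.2]{CNS}. Define $h$ on $\partial\Omega$ by
\begin{align*}
F'\big((D^2\varphi)'+h\,\mathrm{II}\big)=\theta-\frac\pi2.
\end{align*}
By the implicit function theorem, $h$ is bounded in $C^2$, and we extend it to $\overline\Omega$ with a comparable bound. Let $\mu>0$ be the minimum of $(u-\varphi)_\nu-h$ on $\partial\Omega$, attained at $x_0$. Step 1 with $w=h+\mu-(u-\varphi)_\nu$ gives $u_{\nu\nu}(x_0)\leq C$. Thus $D^2u(x_0)$ is bounded, so $F'((D^2u)')+\frac\pi2-\theta\geq c$ at $x_0$. This implies $\mu\geq c'>0$. Consequently $F'((D^2u)')+\frac\pi2-\theta\geq c''>0$ on all of $\partial\Omega$, which forces $u_{\nu\nu}\leq C$.

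\emph{Step 3.} Let $b=\ln\Delta u$, $k_0=\max_{\partial\Omega}b$ and $v(k)=\Vol_g\{b>k\}$. By Step 2 and Lemma \ref{sobolev}(1), $k_0\leq C$ and $\Vol_g(\Omega)\leq C$. For $k\geq k_0$, test \eqref{J} with $1-e^{-2c_0(b-k)_+}$. This gives $\int_{\{b>k\}}|\nabla_gb|^2dv_g\leq Cv(k)$. By Lemma \ref{sobolev}(1) and H\"older's inequality,
\begin{align*}
I(k):=\int_\Omega(b-k)_+\,dv_g\leq Cv(k)^{1+1/n}.
\end{align*}
Since $I'=-v$ almost everywhere, $I^{1/(n+1)}$ decreases at a rate at least $1/C$ as long as it is positive. Hence $\max_{\overline\Omega}b\leq k_0+C$, and the proof is complete.
\end{proof}

\end{document}
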